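\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\half}{\tfrac12\Z^3}
\newcommand{\Gcal}{\mathcal{G}}

\newtheorem{theorem}{Theorem}
\newtheorem*{theorembis}{Theorem 1$'$}
\newtheorem*{theoremter}{Theorem 1$''$}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}

\title{Chaotic directions are negligible on every\\ symmetric periodic surface of genus three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that on every regular level of genus three of an even triply periodic function, almost every direction of planes cuts only curves that lie in strips. No genericity is assumed. In particular, the measure-zero form of Novikov's conjecture holds for the dispersion law $\cos x+\cos y+\cos z$.
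\end{abstract}

\renewcommand{\abstractname}{R\'esum\'e}
\begin{abstract}
Sur tout niveau r\'egulier de genre trois d'une fonction paire triplement p\'eriodique, presque toute direction de plans ne d\'ecoupe que des courbes contenues dans des bandes. C'est en particulier le cas pour $\cos x+\cos y+\cos z$.
\end{abstract}

\section{Introduction}

The Arnoux--Rauzy algorithm subtracts the two smallest entries of a positive triple from the largest one \cite{AR91}. It can be iterated forever only on a set of measure zero, the Rauzy gasket \cite{AS13}. The associated words can be wild: Andrieu constructed one whose Rauzy fractal is contained in no strip of the plane \cite{And21}.

The same gasket, and the same question of confinement to a strip, appear in Novikov's problem on electrons in a magnetic field \cite{Nov82,DHS}. Let $f$ be a smooth function on $\T^3=\R^3/\Z^3$ and let $H$ be a nonzero vector. The \emph{trajectories} are the orbits in $\R^3$ of the vector field $H\times\nabla f$. They run along the sections of the surfaces $\{f=c\}$ by the planes orthogonal to $H$. We call $(H,c)$ \emph{chaotic} if some trajectory at level $c$ is unbounded in all directions of its plane, that is, lies in no strip.

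Zorich and Dynnikov described the non-chaotic regimes, and Tsarev and Dynnikov found chaotic ones; see \cite{Zor84,Dyn99,DMN22}. Novikov and Maltsev conjectured that chaotic directions are rare. In the form stated in \cite{AHS16b}, they should have Hausdorff dimension less than $2$, hence measure zero, for \emph{every} surface. For the skew polyhedron $\{4,6|4\}$, De Leo and Dynnikov described them by means of the Rauzy gasket and proved that they have measure zero \cite{DD09}. Avila, Hubert and Skripchenko then obtained the dimension bound \cite{AHS16a}. Centrally symmetric regimes of genus three, the smallest genus that allows chaos, have been studied by renormalization in \cite{Dyn08,Skr12} and in the work reported in \cite{PR21}. They depend on three parameters. A given surface only traces a two-dimensional family in this space, on which a statement about almost every parameter gives no information. To our knowledge, the question has remained open even for the standard example $\cos x+\cos y+\cos z$ (see \cite{DeL} for numerical studies).

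In this note we settle the measure question for each of these surfaces.

\begin{theorem}\label{th:surface}
Let $f$ be a smooth even function on $\T^3$, and let $c$ be a regular value such that $\{f=c\}$ is connected of genus $3$. The set of directions $H$ for which $(H,c)$ is chaotic has Lebesgue measure zero.
\end{theorem}

\begin{theorembis}
Let $f(x)=\sum_{i=1}^3a_i\cos 2\pi x_i$, where $a_1,a_2,a_3>0$ satisfy the strict triangle inequalities. For almost every direction $H$, every trajectory, at every level, lies in a strip.
\end{theorembis}

Both statements follow from a result in which the level may depend on the direction. Call $(H,c)$ \emph{simple} if $c$ is a regular value, $\{f=c\}$ is connected of genus $3$, the coordinates of $H$ are rationally independent, and the height $\langle H,\cdot\rangle$ has on $\{f=c\}\subset\T^3$ only nondegenerate critical points, whose heights are distinct modulo $\langle H,\Z^3\rangle$.

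\begin{theoremter}
Let $f$ be a smooth even function on $\T^3$. The set of directions $H$ for which some simple pair $(H,c)$ is chaotic has measure zero.
\end{theoremter}

The core of the proof is Theorem \ref{th:graph}: in the parameter space, the chaotic set meets every $C^1$ graph over the directions in a null set. We magnify the graph near a density point and obtain a plane. A parity argument shows that this plane is rational, of one of two kinds, and we then prove that the graph cannot keep imitating such planes. We do not obtain the bound on the Hausdorff dimension, and we do not treat higher genus.

The use of systems of isometries in this problem is due to Dynnikov \cite{Dyn08}, and we renormalize them by Stallings folds. Lemma \ref{lem:forest} is a form of Gaboriau's criterion for independent generators \cite{Gab97}. Lemma \ref{lem:norm}(2) is an inequality of Paley--Ursell type \cite{PU30}. The role of the centres of symmetry recalls that of one-sided leaves in \cite{DN90}.

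\section{Preliminaries}

Let $G$ be the group of maps $x\mapsto\pm x+v$ of $\R^3$, with $v\in\Z^3$. Those with a minus sign are \emph{inversions}. We write $H(v)=\langle H,v\rangle$. The \emph{rank} of $H$ is that of the group $H(\Z^3)$.

A \emph{skeleton} is a connected trivalent graph $\Theta$ with an action of $G$ and a \emph{height} $\varphi:\Theta\to\R$, strictly monotone on each edge, such that $\varphi(\pm x+v)=\pm\varphi(x)+H(v)$. We require that $\Z^3$ act freely, that $\Theta/\Z^3$ have four vertices, and that each vertex be a \emph{merge} (two edges below, one above) or a \emph{split} (the opposite). Lengths are measured by $|d\varphi|$.

The graph $\Theta/\Z^3$ has first Betti number $3$, so the inversion acts as $-1$ on its homology. By the Lefschetz formula it has four fixed points. Hence $\Theta/G$ is a tree with four leaves and five edges. The points of $\Theta$ above the leaves are the \emph{centres}. We identify the centre fixed by $x\mapsto 2m-x$ with $m\in\half$. If $m_0,\dots,m_3$ are the centres of a lift of the tree, their inversions generate $G$, so the vectors $2(m_j-m_0)$ form a basis of $\Z^3$. We call it \emph{adapted}. Six of the seven nonzero classes of $\Z^3/2\Z^3$ are of the form $2(m-m')$ with $m,m'$ centres. We denote the seventh by $b$.

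\begin{definition}
Let $o_1,o_2$ be merges representing the two $G$-orbits of vertices. A \emph{system} consists of a skeleton, two numbers $T_1,T_2>0$ whose sum is the length of $\Theta/G$, and, for each $i$, two descending rays that leave $o_i$ by its two lower edges. The two points at distance $s>0$ along these rays are joined by a \emph{link of type $i$ and margin $T_i-s$}, and so are their images under $G$. The points of a given height and the links of positive margin form a \emph{level graph}, whose components are the \emph{clusters}.
\end{definition}

Put $h_i=\varphi(o_i)-T_i$. Summing the lengths of the edges gives $h_1+h_2=H(\beta)$, where $\beta\in\half$ depends only on the combinatorics. So, once the combinatorics and $T$ are fixed, the system is determined by the \emph{parameter}
$$z=(H,h_1)\in\R^4 .$$
The five lengths are affine functions of $z$, and we only consider parameters where they are positive. Sliding the vertices slightly down the rays changes $T$ and changes the clusters only by contracting finite trees. We may therefore assume that the levels under discussion contain no vertex.

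The parameter $z$ \emph{has a hole} if some finite cluster is touched by no link of margin $0$. This is an open condition, invariant under small rescalings of $z$. Otherwise $z$ is \emph{full}.

Place $\Theta$ equivariantly in $\R^3$. All our systems will be \emph{planar}: for each parameter considered, the clusters of height $\zeta$ are represented by disjoint connected open subsets of the plane $\{H=\zeta\}$, at bounded distance from them and compatibly with translations.

\begin{lemma}\label{lem:forest}
If $z$ is full, the level graphs have no cycle.
\end{lemma}

\begin{proof}
Modulo $\Z^3$, the points and the links of positive margin have the same total measure $2(T_1+T_2)$. A cycle would persist on an interval of heights. Take a subgroup of finite index of $\Z^3$ under which the translates of these cycles are disjoint, and delete one link from each translate. The clusters are unchanged, hence infinite at almost every height, but links now have smaller density than points. This is impossible: in a large box every point is joined to the boundary, so there are at least as many links as points, up to a boundary term.
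\end{proof}

Let $t=(t_1,t_2)$ with $0<t_i\le T_i$. A \emph{$t$-path} moves in $\Theta$ and may jump across links of type $i$ and margin at least $t_i$. Its \emph{length} is the distance travelled in $\Theta$. A \emph{$t$-loop of period $v\neq0$} is a $t$-path from a point $x$ to $x+v$. The \emph{$t$-clusters} are the classes of points joined by $t$-paths of length $0$. A \emph{horizontal loop} is a $t$-loop of length $0$, for some $t$. We write $\eta$-loop when $t=(\eta,\eta)$.

\begin{lemma}\label{lem:loops}
Let $z$ be full and $\mu=\min(t_1,t_2)$.
\begin{enumerate}
\item[(1)] A $t$-loop of period $v$ and length $\ell<\mu/2$ yields a $(t_1-\ell,t_2-\ell)$-loop of period $v$ along which the height is monotone. Its length is $|H(v)|$.
\item[(2)] Two $t$-loops through the same point, of lengths less than $\mu/4$, have parallel periods.
\item[(3)] The period of a $t$-loop of length less than $\mu/8$ is a multiple of a primitive vector of Euclidean norm $O(1/\mu)$.
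\item[(4)] If a $t$-cluster is infinite, there are arbitrarily short $t$-loops, and there is a horizontal loop.
\end{enumerate}
\end{lemma}

\begin{proof}
The links of positive margin sweep out triangles glued to $\Theta$ along two sides. So their union $X$ with $\Theta$ retracts onto $\Theta$. We use the following \emph{transport} property. Take two points joined by links of margin at least $\mu$, and move both up, or both down, by $s<\mu$ along arbitrary paths. Then the new points are joined by links of margin at least $\mu-s$, and the closed path so formed is contractible in $X$. This is clear when $s$ is smaller than every edge: each link slides along its rays, and when a point has two continuations, these are joined by a link of margin at least $T_i-s$. The general case follows by iteration.

(1) Transport the whole loop to the height of its first point, and finish with a monotone segment.

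(2) Two loops with independent periods do not commute in the free group $\pi_1(\Theta/\Z^3)$. Their commutator is then a closed path that is not contractible in $X$. Transporting it to a single height contradicts Lemma \ref{lem:forest}.

(3) If the period has norm at least $C/\mu$, with $C$ large, choose along the loop more than a large constant times $1/\mu$ points that are well separated in $\R^3$ and within $O(1/\mu)$ of each other. Two of them are $\mu/10$-close in $\Theta/\Z^3$. This gives a loop of length less than $\mu/4$ whose period has norm $O(1/\mu)$. Apply (2).

(4) The cluster accumulates in the compact graph $\Theta/\Z^3$. So a suitable point of it carries $t$-loops with infinitely many periods, all as short as we like. By (2) these periods are parallel. Their heights are bounded, hence zero, and we apply (1).
\end{proof}

Suppose that $z$ is full, that the $t$-clusters are finite, and that none of them contains two links whose margins are exactly the corresponding $t_i$. By Lemma \ref{lem:forest}, the space $\Theta(t)$ of $t$-clusters is then a skeleton, and its tree has length $t_1+t_2$. With the images of the rays, and $t$ in place of $T$, it is a system with the same holes. If $H$ has rank $3$, this applies to all $t$ outside countably many lines, by Lemma \ref{lem:loops}(4).

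We say that $t$ is \emph{$\delta$-thick at scale $\eta$} if $t\in[\eta,2\eta]^2$ and $\Theta(t)$ is a skeleton whose five lengths are at least $\delta\eta$. For $u\in\R^4$, let $\|u\|_t$ be the largest absolute value at $u$ of the linear parts of these lengths. Linear forms carry the dual norm, and $v\in\R^3$ is viewed as the form $z\mapsto H(v)$. On $\R^3$, this norm is comparable to the sup norm in an adapted basis of $\Theta(t)$. We also have $\|(0,1)\|_t\asymp1$ and $\|z\|_t\lesssim\eta$. Here $z$ stays in a compact set, and implicit constants depend only on this set, the initial system and $\delta$.

\begin{lemma}\label{lem:norm}
Let $t$ be $\delta$-thick at scale $\eta$.
\begin{enumerate}
\item[(1)] If $t'\le t$ is $\delta$-thick at scale $\eta'$, then $\|u\|_t/\eta\lesssim\|u\|_{t'}/\eta'$. Likewise $|u|\lesssim\|u\|_t/\eta$, and $\|\xi\|_t\lesssim|\xi|/\eta$ for every form $\xi$.
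\item[(2)] For $v\in\R^3$, we have $\|v\|_t\lesssim|v|+|H(v)|/\eta$.
\item[(3)] There is $r>0$, independent of $\eta$, such that on the ball $\|z'-z\|_t\le2r\eta$ the system $\Theta(t)$ keeps its combinatorics and is $\delta/2$-thick.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) An edge of $\Theta(t)$ maps to a path of the same length in $\Theta(t')$. Its ends are joined to vertices by paths of lengths $t_i-t'_i$. So its length is, up to a constant term, a signed sum of $O(\eta/\eta')$ lengths of $\Theta(t')$. The same argument applies to $\Theta$ itself, and the last inequality follows by duality.

(2) Modulo $\Z^3$, the graph $\Theta$ has bounded length and covers each edge of $\Theta(t)$ with a multiplicity that varies by at most $4$. So $t$-clusters have $O(1/\eta)$ points. Hence an adapted basis of $\Theta(t)$ satisfies $|v_i|\lesssim1/\eta$, and also $|H(v_i)|\lesssim\eta$. If $H(v)=0$, the coordinates of $v$ are $\pm\det(v,v_i,v_j)$, and
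$$|\det(v,v_i,v_j)|\lesssim|v|\,\big(|v_i||H(v_j)|+|v_j||H(v_i)|\big)\lesssim|v|.$$
The component of a general $v$ along $H$ is handled by (1).

(3) Move $z$ along a segment. As long as the combinatorics persists, the five lengths stay above $\delta\eta/2$, and by (1) those of $\Theta$ stay positive. Persistence is an open condition, because the $t$-clusters are finite and form a compact family modulo $\Z^3$. It is also closed. Indeed their sizes remain $O(1/\eta)$, and a link of margin exactly $t_i$ touching a new cluster in the limit would create, just before, a vertex inside an edge of $\Theta(t)$.
\end{proof}

\section{Results}

Fix a planar system and a vector $n\in\R^3$. Let $h$ be a $C^1$ function on an open subset of the plane $\{H: H(n)=1\}$, and put $z(H)=(H,h(H))$. Let
$$E=\{H:\ H\text{ has rank }3,\ z(H)\text{ is full},\ h(H)\notin H(\half)\}.$$
We are going to prove that $E$ is negligible, and we may restrict $H$ to a compact set. A \emph{time of shape $(\delta,g)$} for $H$ is a pair $t=4^{-k}g$, with $g\in([1,2]\cap\Q)^2$, that is $\delta$-thick at scale $4^{-k}$. The first lemma provides infinitely many times to every point of $E$.

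\begin{lemma}\label{lem:thick}
Let $z$ be full.
\begin{enumerate}
\item[(1)] For each small rational $\theta>0$, there are $\delta>0$ and a finite set $\Gcal$, depending only on $\theta$, with the following property. If no $\eta$-loop has length at most $\theta\eta$, then $\eta g$ is $\delta$-thick at scale $\eta$ for some $g\in\Gcal$.
\item[(2)] If $H$ has rank $3$, this hypothesis holds with $\theta=10^{-4}$ for infinitely many $\eta=4^{-k}$.
\end{enumerate}
\end{lemma}

\begin{proof}
See Section \ref{sec:thick}.
\end{proof}

\begin{definition}
A hyperplane of $\R^4$ is \emph{special} if its equation is $h_1=H(m)$ with $m\in\half$ (first kind), or $H(v_0)=0$ with $v_0\in\Z^3$ primitive and $v_0\equiv b \bmod 2$ (second kind).
\end{definition}

\begin{lemma}\label{lem:special}
If a nonempty open subset of a linear hyperplane consists of full parameters, the hyperplane is special.
\end{lemma}

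\begin{proof}
See Section \ref{sec:special}.
\end{proof}

To a time $t$ of $H$, at scale $\eta$, we attach the ellipse
$$B(H,t)=\{H':\ H'(n)=1,\ \|dz_H(H'-H)\|_t\le r\eta\}.$$
Lemma \ref{lem:norm}(2), applied to the vectors $v$ with $H(v)=0$, gives $|H'-H|\lesssim\eta$ on this ellipse. Since $h$ is $C^1$ and $\|(0,1)\|_t\asymp1$, the surface $z(B(H,t))$, measured with the norm $\|\cdot\|_t/\eta$, is $C^1$-close to its tangent disc when $\eta$ is small.

Consider a sequence of times $t_j$ of points $H_j$, with a fixed $\delta$, finitely many $g$, and scales $\eta_j\to0$. Divide the system $\Theta(t_j)$ by $\eta_j$ and write it in an adapted basis. The relevant parts of the rays cross $O(1/\delta)$ edges, so there are finitely many possible combinatorics. Along a subsequence, we thus obtain one planar system, and in its parameter space a sequence of surfaces $L_j$ converging in the $C^1$ topology to a flat disc $D$. The rescaled forms $\eta_jn$ are bounded, by Lemma \ref{lem:norm}(1), and equal $1$ on $L_j$. Hence $D$ spans a linear hyperplane $W$. We call $D$ and $W$ a \emph{limit disc} and a \emph{limit hyperplane}. Area on $L_j$ is comparable to normalized Lebesgue measure on $B(H_j,t_j)$.

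The next lemma says that a definite proportion of points escape from a special hyperplane.

\begin{lemma}\label{lem:exit}
Suppose that the interior of $D$ consists of full parameters, so that $W$ is special. Along a subsequence, there are sets $S_j\subset B(H_j,t_j)$, of relative measure bounded below, with the following property. To each point of $S_j\cap E$ one can assign a time of scale at most $\eta_j$, with a shape in a fixed finite set, so that no sequence of these times with $j\to\infty$ has a special limit hyperplane.
\end{lemma}

\begin{proof}
See Section \ref{sec:exit}.
\end{proof}

\begin{theorem}\label{th:graph}
The set $E$ has Lebesgue measure zero.
\end{theorem}

\begin{proof}
Fix a shape. If two ellipses of this shape meet, the one of smaller scale lies in a bounded dilate of the other. This follows from Lemma \ref{lem:norm}(1) and (3), applied at a common point. So Vitali's covering lemma holds for these ellipses, and with it the density theorem: almost every point of a measurable set, if it has infinitely many times of this shape, is a density point of the set along its ellipses.

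Call a time \emph{$\sigma$-good} if its tangent disc contains a point whose $\sigma\eta$-neighbourhood, for $\|\cdot\|_t$, consists of parameters with holes. At a $\sigma$-good time of small scale, a proportion of the ellipse that is bounded below lies outside $E$. So almost every point of $E$ has only finitely many $\sigma$-good times, for each shape with $\delta$ rational and each rational $\sigma>0$.

Suppose that $E$ has positive measure. Consider the countably many sets of the form: points of $E$ with no $\sigma$-good time below a given scale, for a given finite set of shapes. By Lemma \ref{lem:thick}, we can choose $H\in E$ with infinitely many times $t_j$ of one shape, which satisfies the conclusion of the previous paragraph and is a density point of each of these sets to which it belongs.

Take a limit disc of the times $t_j$. Holes are stable, so if its interior contained a parameter with a hole, infinitely many $t_j$ would be $\sigma$-good for some $\sigma$. Hence Lemma \ref{lem:exit} applies. There is $\sigma>0$ such that, for $j$ large, all the times it assigns are $\sigma$-good. Otherwise some sequence of them would have a full limit disc, and so a special limit hyperplane by Lemma \ref{lem:special}. Thus every point of $S_j$ either lies outside $E$ or has a $\sigma$-good time of scale at most $\eta_j$. This contradicts the choice of $H$.
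\end{proof}

\section{Proof of Lemma \ref{lem:thick}}\label{sec:thick}

(1) Put $\delta=\theta/1000$ and $\Gcal=\{(1+\theta p/100,\,1+\theta q/100):p,q=0,\dots,4\}$. For $t\in\eta\Gcal$, the $t$-clusters are finite by Lemma \ref{lem:loops}(4). Let $e_i(t)$ be the link of margin $t_i$ on the rays of $o_i$. If $t$ is not $\delta$-thick, some $t$-path of length at most $2\delta\eta$ joins a link $e_i(t)$ to a different link $\gamma e_j(t)$, with $\gamma\in G$. The case where $i=j$ and $\gamma$ is a translation is excluded by hypothesis. There remain four kinds of obstruction, according to $\{i,j\}$ and to whether $\gamma$ is an inversion. Up to sign and to a constant depending on $\gamma$, the difference of heights of the two links is $t_1-t_2$, $t_1+t_2$, $2t_1$ or $2t_2$.

Two obstructions of the same kind, at two points of $\eta\Gcal$, involve the same $\gamma$. Otherwise, sliding the links to common margins would produce an $\eta$-loop of length less than $\theta\eta$. So each kind affects only one row, column or diagonal of the grid. At most $20$ of the $25$ points are affected.

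\medskip

(2) Suppose that the conclusion fails. For every small $\eta$, a generic skeleton $\Theta(t)$ with $t\in[2\eta,4\eta]^2$ then has a loop of length at most $16\theta\eta$. A shortest loop goes back and forth between two leaves of the tree, so its period is primitive. By Lemma \ref{lem:loops}(1), we obtain a monotone $\eta$-loop with primitive period $v$ and length $|H(v)|\le\eta/100$.

Start with such a vector $v_1$. Put $\ell_j=|H(v_j)|$ and $\eta_j=50\ell_j$, and let $v_{j+1}$ be a vector obtained for $\eta=\eta_j$. Then $\ell_{j+1}\le\ell_j/2$, so $v_1,v_2,v_3$ are pairwise non-parallel. Both $v_1$ and $v_2$ are periods of monotone $\eta_1$-loops, and both $v_2$ and $v_3$ are periods of monotone $\eta_2$-loops.

Take $t$ generic, slightly below $(\eta_2,\eta_2)$. In the tree $\Theta(t)/G$, a monotone loop can turn back only at a leaf. The loops of $v_2$ and $v_3$ have disjoint images, by Lemma \ref{lem:loops}(2). So each image is the path between two leaves and contains one vertex. These paths have lengths $\ell_2/2$ and $\ell_3/2$, and the middle edge has length
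$$t_1+t_2-(\ell_2+\ell_3)/2>\eta_2 .$$

Let $i$ be the type of the vertex on the path of $v_2$. Increase $t_i$ by less than $\eta_2/2$, keeping the other coordinate fixed. This only removes links within $\eta_2/2$ of that vertex, so the loop of $v_3$ survives and does not meet it. The loop of $v_2$ survives as long as $t_i\le\eta_1$. The description of the tree therefore remains valid, and we can repeat the operation until $t_i$ is close to $\eta_1$.

The middle edge is now longer than $\eta_1/2>\ell_1$. The monotone loop of $v_1$ is still a $t$-loop, and it cannot cross this edge. So $v_1$ is parallel to $v_2$ or to $v_3$, a contradiction. \qed

\section{Proof of Lemma \ref{lem:special}}\label{sec:special}

We first describe the full parameters of rank $2$.

\begin{lemma}\label{lem:rank2}
Let $z$ be full, and let the kernel of $H$ in $\Z^3$ be $\Z v$, with $v\neq0$.
\begin{enumerate}
\item[(1)] Suppose that there is a horizontal loop. Then there is one of period $v$, and $v\not\equiv b$. Moreover, two centres $A$ and $B$ have finite clusters, both touched by links of margin $0$. These links are all of type $1$ for $A$, and all of type $2$ for $B$.
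\item[(2)] If $v\not\equiv b$, then $h_1\in H(\half)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Call a centre $m$ \emph{paired} if $m+v/2$ is a centre. Modulo $\Z^3$, no centre is paired if $v\equiv b$, and exactly two are paired otherwise. In the level graph of $m$ taken modulo $v$, the inversion about $m$ fixes two points if $m$ is paired, and one point if not. It preserves no link, because it exchanges merges and splits.

(1) A periodic plane curve whose period is a multiple of $v$ meets its translate by $v$. By planarity, a cluster invariant under a nonzero multiple of $v$ is therefore invariant under $v$. This gives a horizontal loop of period $v$.

The loop persists on an interval of heights, and $H(\Z^3)$ is dense. So every level contains periodic lines of direction $v$, with bounded gaps. A cluster cannot contain two disjoint such lines, since it would contain a cycle. By planarity, every cluster lies in a strip, and is thus finite modulo $v$.

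If the cluster of a centre $m$ is infinite, it is a tree invariant under $v$. Its quotient has Euler characteristic $0$, so the inversion fixes an even number of its points, and $m$ is paired. Hence each unpaired centre $m$ has a finite cluster. As $z$ is full, this cluster is touched by a link of margin $0$, of some type $i$, and then $h_i\in H(m+\Z^3)$. If two inequivalent unpaired centres $m,m'$ shared a type, we would get $m-m'\in\Z^3+\R v$, that is, $m'\equiv m+v/2$, which is absurd. So there are exactly two classes of unpaired centres, one for each type.

(2) By (1), we may assume that there is no horizontal loop. Suppose that $h_1\notin H(\half)$. Call a level \emph{regular} if it contains no vertex and no link of margin $0$. We may assume that the levels of the centres are regular. Modulo $v$, each regular level graph is a forest whose components are all infinite.

Choose a linear form $y$ that vanishes on $v$ and is independent of $H$. Extend it to $\Theta$ equivariantly, constant on each open edge. A \emph{window} is the finite subgraph of a level graph, modulo $v$, where $y$ lies in a given interval much longer than the range of the links. A component of a window is \emph{crossing} if it is linked to the outside on both sides. Enlarging a window cannot increase the number of crossing components.

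Let $n_0$ be the minimum of this number over all windows of all regular levels. A window that attains it persists on an interval of heights. Since $H(\Z^3)$ is dense, every regular level contains a translate of it. So at every regular level, all large enough windows have exactly $n_0$ crossing components.

Take a large window symmetric about a centre $m$. The inversion permutes its components. An invariant component is a tree, and contains exactly one fixed point. The component of a fixed point reaches the outside, hence is crossing by symmetry. So $n_0$ has the parity of the number of fixed points. It is even if $m$ is paired, and odd if not. Both cases occur when $v\not\equiv b$, a contradiction.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:special}]
Let $U$ be a nonempty open subset of a non-special hyperplane. By Lemma \ref{lem:rank2}(2), it suffices to find in $U$ a parameter of rank $2$, with kernel $\Z v$, such that $v\not\equiv b$ and $h_1\notin H(\half)$. Recall that the primitive vectors in a given primitive congruence class have dense directions.

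Suppose first that the hyperplane is $H(\xi)=0$, so that $h_1$ is free. If $\xi$ is parallel to a primitive integer vector $v$, then $v\not\equiv b$, and a generic point of $U$ will do. Otherwise, at most one direction $H$ in the hyperplane has rank $1$. We intersect $U$ with $\{H(v)=0\}$ for a suitable primitive $v\not\equiv b$, and choose $h_1$ generic.

Suppose now that the hyperplane is $h_1=H(\xi)$, with $\xi\notin\half$. We need a primitive $v\not\equiv b$ such that $\{H(v)=0\}$ meets $U$ and $\xi\notin\half+\R v$. A generic point of the intersection will then do. If $\xi\notin\Q^3$, the condition on $\xi$ excludes at most one direction of $v$. If $\xi\in\Q^3$, let $N>1$ be the order of $2\xi$ in $\Q^3/\Z^3$, and let $p$ be a prime factor of $N$. The condition can fail only if $v$ is proportional modulo $p$ to $2N\xi$, which is nonzero modulo $p$. We can avoid this together with $v\equiv b$, even when $p=2$.
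\end{proof}

\section{Proof of Lemma \ref{lem:exit}}\label{sec:exit}

We work in the rescaled system. Its times at scale $4^{-k}$ are times of the original system at scale $4^{-k}\eta_j$. Let $U\subset W$ be the open set of full parameters obtained by slightly rescaling the interior of $D$. For a point of $L_j$, let $\lambda$ denote a form that vanishes on the tangent hyperplane of the cone over $L_j$. The limit hyperplanes are the kernels of the limits of these forms, normalized.

\subsection*{Hyperplanes of the first kind}

Let $W=\{h_1=H(m_0)\}$.

\medskip
\noindent\emph{Step 1: on part of $W$, a centre has a finite cluster.}
Take a point of $U$ of rank $1$. Its level graphs are doubly periodic and contain infinite clusters, so there is a horizontal loop. This loop persists at the nearby points where $H$ still vanishes on its period. Choose such a point $z_1\in U$ of rank $2$, and let $v,A,B$ be given by Lemma \ref{lem:rank2}(1). Denote by $C_A$ and $C_B$ the two finite clusters.

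These finite sets persist for $z$ near $z_1$, at the heights of $A$ and $B$. Their internal links keep margins bounded below. Let $s_A(z)$ be the largest margin among the links that touched $C_A$ with margin $0$ at $z_1$, and define $s_B(z)$ likewise. Each of these margins has the form $H(m)-h_i$, with $m\in\half$. On $W$ it equals $H(m')$ for some $m'\in\half$, and it vanishes at $z_1$, so $m'\in\frac12\Z v$. Moreover, $s_A<0$ or $s_B<0$ would give a hole. So on $U$, near $z_1$, both $s_A$ and $s_B$ are nonnegative multiples of $\ell/2$, where $\ell=|H(v)|$.

Take such a point $z$ of rank $3$, and $t=(s_A+\tau_1,s_B+\tau_2)$ with $\tau_1,\tau_2>0$ tiny and generic. In the tree $\Theta(t)/G$, the leaf $A$ is attached to the vertex of type $1$ by an edge of length $\tau_1$. The leaf $B$ is attached to the vertex of type $2$ by an edge of length $\tau_2$. The rest of the tree is therefore the path between the two other leaves, and it has length $s_A+s_B$.

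The horizontal loop at $z_1$ gives at $z$ a monotone loop of length $\ell$, with margins bounded below. By transport, the $t$-clusters along it have $\gtrsim1/\ell$ points. For $z$ close to $z_1$, it thus avoids $A$ and $B$, and must run back and forth along the remaining path. Hence $s_A+s_B\le\ell/2$, and one of $s_A,s_B$ vanishes.

Exchanging the two types if necessary, we get a nonempty open set $U'\subset U$ near which $s_A$ is a single form $d=H(m)-h_1$, with $W=\{d=0\}$. At the points of $L_j$ near $U'$ that come from $E$, we have $d>0$: indeed $d<0$ gives a hole, and $d=0$ is excluded by the definition of $E$.

\medskip
\noindent\emph{Step 2: the periods of short loops lie in a lattice of rank $2$.}
Shrinking $U'$, choose a small $t^0$ such that $\Theta(t^0)$ has constant combinatorics near $U'$, and no link of type $i$ with margin in $(d,t^0_i]$ touches $C_A$ when $d\geq0$. Let $\Gamma$ be the translation subgroup of the group generated by the inversions at the three leaves other than $A$. It is spanned by two vectors of a basis of $\Z^3$. It contains the period of every $t^0$-loop that avoids the orbit $G\cdot C_A$.

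Let $\eta$ be small, with $\eta\ge2d>0$. An $\eta$-loop that avoids $G\cdot C_A$ also has its period in $\Gamma$. Indeed, each of its jumps can be slid along the rays up to the margin $t^0_i$ without meeting $G\cdot C_A$. On the other hand, $C_A$ continues as an $\eta$-cluster over a height $\eta-d\geq\eta/2$ on each side, so no loop shorter than $\eta/2$ passes through it. By Lemma \ref{lem:loops}(3), an $\eta$-loop of length at most $\theta\eta$ therefore gives a primitive vector $w$ with
\begin{equation}\label{eq:short}
w\in\Gamma,\qquad |w|\lesssim1/\eta,\qquad|H(w)|\le\theta\eta .
\end{equation}

\medskip
\noindent\emph{Step 3: choice of the times.}
Let $K\ge2$. At each point of $L_j$ near $U'$ with $d>0$, let $\eta$ be the power of $4$ in $[Kd,4Kd)$. Here $L_j$ is a graph over $H$, on which $d$ and its Lipschitz constant tend to $0$. Cover the region where $\eta$ has a given value by squares of side $\eta$. For $j$ large, the value on these squares differs from $\eta$ by a factor at most $4$, so the squares overlap boundedly.

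We may assume that $H$ does not vanish on $\Gamma$ in $U'$. The primitive vectors of $\Gamma$ of norm about $R$ have directions $\gtrsim R^{-2}$ apart. So $O(1+R^2\eta)$ of them satisfy \eqref{eq:short} somewhere in a given square, each on a proportion $O(\theta/R)$ of it. Summing over dyadic $R\lesssim1/\eta$, we see that \eqref{eq:short} holds on a set of area $O(\theta)$. Fix $\theta$ small, and let $S_j$ be the complement of this set in the part of $L_j$ near $U'$. By Lemma \ref{lem:thick}(1), each point of $S_j\cap E$ has a time $t$ at scale $\eta$, with a shape that ranges in a finite set independent of $K$.

At this time, the edge at $A$ has length $t_1-d$, so $\|d\|_t\le1$. Write $\lambda=d-\xi$ with $\xi\in\R^3$. Then $|\xi|\to0$ as $j\to\infty$, and $H(\xi)=d(z)$. The bound $\|z\|_t\lesssim\eta$ and Lemma \ref{lem:norm}(2) give
$$1/K\lesssim\|\xi\|_t\lesssim1/K+o(1).$$
For $K$ large, every limit of $\lambda$ differs from a form of the first kind by a nonzero vector shorter than all nonzero vectors of $\half$. Its kernel is not special.

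\subsection*{Hyperplanes of the second kind}

Let $W=\{H(v_0)=0\}$. Let $W_j$ be the intersection of $W$ with the affine hyperplane, given by the rescaled form $n$, that contains $L_j$. We view $L_j$ as a graph over a disc of $W_j$. The function $a=H(v_0)$ on $L_j$ tends to $0$. It is a nonzero affine function on the ellipse $B(H_j,t_j)$. So, along a subsequence and up to the sign of $v_0$, there are a disc $U_0$ of fixed size and numbers $a_j\to0$ such that, above $U_0$,
$$a_j\le a\le2a_j,\qquad|\nabla a|\lesssim a_j .$$
Let $U_1$ be the concentric disc of half the radius. Let $\varepsilon>0$ be small, to be fixed below, and let $\eta$ be the power of $4$ with $\varepsilon\le a_j/\eta<4\varepsilon$.

\medskip
\noindent\emph{Step 1: thick points on $W$.}
On $W$, the number $H(v)$ depends only on the class $\bar v\in\Z^3/\Z v_0\simeq\Z^2$. For $\bar v\neq0$, the set where $|H(\bar v)|\le s$ has area $O(s/|\bar v|)$ in $U_1$. Summing, we get
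\begin{equation}\label{eq:count}
\operatorname{area}\{z\in U_1:\ |H(\bar v)|\le s\text{ for some }0<|\bar v|\le X\}\lesssim sX .
\end{equation}
Almost every point of $U_1$ has rank $2$. Since $v_0\equiv b$, it has no horizontal loop, by Lemma \ref{lem:rank2}(1). So it has no short loop with period parallel to $v_0$. By Lemma \ref{lem:loops}(3) and \eqref{eq:count}, the points with an $\eta$-loop of length at most $\theta\eta$ have area $O(\theta)$. We discard them. We also discard the points at which, for some $R=2^k\geq1$,
\begin{equation}\label{eq:dioph}
|H(\bar v)|\le R\eta\quad\text{for some }\ 0<|\bar v|\le\theta R^{-3}/\eta .
\end{equation}
By \eqref{eq:count}, these too have area $O(\theta)$. Fix $\theta$ small. Lemma \ref{lem:thick}(1) gives a single pair $t=\eta g$ that is $\delta$-thick on a set $F_j$ of remaining points, of area bounded below independently of $j$ and $\varepsilon$.

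\medskip
\noindent\emph{Step 2: transfer to $L_j$.}
Split $F_j$ into cells according to the combinatorics of $\Theta(t)$. In each cell, $\|v_0\|_t\asymp1$: the lower bound holds because $v_0$ is a nonzero integer vector, and the upper bound is Lemma \ref{lem:norm}(2). So there is $u\in\R^4$, on which the form $v_0$ equals $1$, with $\|u\|_t\lesssim1$. Subtracting a multiple $O(1/\eta)$ of a point of the cell, we may assume that $u$ is parallel to the affine hyperplane containing $L_j$. By Lemma \ref{lem:norm}(1), $|u|\lesssim1/\eta$.

Let $z$ be in the cell and $0\le\tau\le3a_j$. If $\varepsilon$ is small enough, the point $z+\tau u$ lies above $U_0$, and Lemma \ref{lem:norm}(3) shows that it has the same $\Theta(t)$, which is $\delta/2$-thick. By the intermediate value theorem, one of these points $z'$ lies on $L_j$. Let $S_j$ be the set of all such points.

The projection $z'\mapsto z'-a(z')u$ is Lipschitz above $U_0$, with a bounded constant, because $|u|\,|\nabla a|\lesssim\varepsilon$. Different cells give disjoint subsets of $L_j$, since $z'$ determines $\Theta(t)$. Hence $S_j$ has area bounded below, and we assign the time $t$ to its points.

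\medskip
\noindent\emph{Step 3: the limits are not special.}
At $z'$, we can write $\lambda=v_0-\xi$, where $\xi$ is a form on $\R^4$ with $|\xi|\lesssim a_j$. Then $\|\xi\|_t\lesssim\varepsilon$, so $\|\lambda\|_t\asymp1$ for $\varepsilon$ small. The coefficient of $h_1$ in $\lambda$ tends to $0$, so no limit is of the first kind.

Suppose that a limit is of the second kind. Along a subsequence, there are then nonzero $v\in\Z^3$ and $\kappa\in\R$, with $\|v\|_t$ and $\kappa$ bounded, such that $\|v-\kappa\lambda\|_t=o(1)$. Evaluating at $z'$, where $\lambda$ vanishes, gives $H(v)=o(\eta)$ there. As $H(v_0)\ge\varepsilon\eta$ at $z'$, the vector $v$ is not a multiple of $v_0$, so $\bar v\ne0$.

An adapted basis of $\Theta(t)$ has Euclidean norms $O(1/\eta)$. Hence $|v-\kappa v_0|=o(1/\eta)$, and so $|\bar v|=o(1/\eta)$. Finally, $|H(\bar v)|\lesssim\eta$ at $z$. Thus $z$ satisfies \eqref{eq:dioph} for a fixed $R$ and large $j$, although such points were discarded. \qed

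\section{Chaotic directions have measure zero}

We now return to surfaces. The height of a point $x\in\R^3$ is $H(x)$, and sections are taken by planes of constant height.

\begin{lemma}\label{lem:below}
If $H$ has rank $3$ and $(H,c)$ is chaotic, then for $c'<c$ all components of the sections of $\{f\le c'\}$ are bounded. In particular, at most one level is chaotic for $H$.
\end{lemma}

\begin{proof}
An unbounded component accumulates in $\T^3$. This gives infinitely many $v\in\Z^3$ and paths from a fixed point $x$ to $x+v$, along which $f<(c+c')/2$ and the height varies as little as we like. Since $H$ has rank $3$, two of these vectors, $v$ and $v'$, are independent, and we may take $H(v)>0>H(v')$. Concatenate translates of the two paths so as to keep the height almost constant. We obtain a bi-infinite curve at bounded distance from a line. Its translates by lattice vectors of suitable heights can be pushed into any given section of $\{f<c\}$, on both sides of any given point. They confine every trajectory of level $c$ to a strip, a contradiction.
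\end{proof}

We use the following classical fact \cite{Zor84,Dyn99}; see also \cite{DHS}. Suppose that $H$ has rank $3$ and that the height has nondegenerate critical points on a regular level $M$. Then $M$ decomposes into cylinders of closed trajectories and minimal components, and a chaotic trajectory lies in a minimal component of genus at least $3$.

\begin{proof}[Proof of Theorem 1$''$]
Let $(H,c)$ be simple and chaotic, and put $M=\{f=c\}$ and $N=\{f<c\}$. The chaotic minimal component $\Omega$ has genus $3$. It is therefore the only minimal component, and is invariant under $x\mapsto-x$. This inversion has no fixed point on $M$, because its fixed points are critical for $f$. No trajectory joins two different saddles, and every loop at a saddle closes up in $\R^3$. By the Poincar\'e--Hopf formula, exactly four saddles $\pm s_1,\pm s_2$ carry no loop, and they lie inside $\Omega$. Choose a small symmetric neighbourhood $V$ of them that meets no closed trajectory of level $c$. Choose the signs so that the sections of $N$ gain a band as the height increases through $s_i$.

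Push $M$ into $N$ by symmetric bumps supported in $V$, so that $s_i$ rises by a small generic amount $T_i$. The sections of the new region $N_T$ have bounded components. Indeed, by Lemma \ref{lem:below} this holds if we also lower the level slightly. Restoring the level only crosses the other critical points, each of which creates or attaches a bounded piece, or closes or fills a bounded loop.

The components of the sections of $N_T$ that border the deformed $\Omega$ form a graph. Its only vertices come from the four displaced saddles. The image $\Lambda$ of $\pi_1(\Omega)$ in $\Z^3$ has rank $3$, since otherwise every trajectory in $\Omega$ would lie in a strip. Take a connected component $\Theta$ of the graph. It is preserved by $\Lambda$ and by an inversion. After moving the origin to the centre of this inversion and identifying $\Lambda$ with $\Z^3$, it is a skeleton. The two descending gradient lines from each displaced $s_i$ project to rays in $\Theta$. Undoing the bumps adds exactly one band for each link of positive margin. So the clusters are the corresponding components of the sections of $N$, and $h_i$ is the height of $s_i$.

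By the stability of Morse functions, this description holds with the same combinatorics for $(H',c')$ close to $(H,c)$. It also holds after further small bumps, which move $h_1$ and $h_2$ freely. In particular the system is planar for all nearby parameters.

Let $Z$ be the set of simple chaotic pairs $(H',c')$ in this neighbourhood for which no closed trajectory meets $V$. For such a pair there is no hole: sliding a finite cluster vertically until it reaches one of the four saddles would give a closed trajectory meeting $V$. There is no cycle in a level graph either, since a cycle through a band encloses one side of that band, which then lies on a closed trajectory. Counting points and links in large boxes, as in Lemma \ref{lem:forest}, shows that their densities are equal. This is the relation
$$h_1+h_2=H'(\beta)$$
required in the definition of a system.

The left-hand side has nonzero derivative in $c'$, because both saddles descend as $N$ grows. By the implicit function theorem, on $Z$ the level $c'$, and hence $h_1$, is given by a smooth function of $H'$. Moreover $h_1\notin H'(\frac12\Lambda)$, since $s_1$ and $-s_1$ have distinct heights modulo $H'(\Z^3)$. By Theorem \ref{th:graph}, the directions occurring in $Z$ form a null set. We may take $V$ in a countable family, so countably many sets $Z$ cover all simple chaotic pairs.
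\end{proof}

\begin{proof}[Proof of Theorem \ref{th:surface}]
It suffices to check that, for fixed $c$, the pair $(H,c)$ is simple for almost every $H$. By Sard's theorem for the Gauss map, the critical points of the height are nondegenerate on an open set of directions of full measure. Locally, their lifts $s_i(H)$ depend smoothly on $H$, with derivatives orthogonal to $H$. For $i\ne j$ and $v\in\Z^3$, the function $H\mapsto\langle H,s_i-s_j-v\rangle$ therefore has the nonzero gradient $s_i-s_j-v$. Its zero set is negligible.
\end{proof}

\begin{proof}[Proof of Theorem 1$'$]
The critical values of $f$ are $\pm a_1\pm a_2\pm a_3$. By the triangle inequalities, $0$ is a regular value, and $\{f\le0\}$ contains exactly the minimum and the three critical points of index $1$. So $\{f=0\}$ is connected of genus $3$. The translation by $(\frac12,\frac12,\frac12)$ changes $f$ into $-f$. Hence $(H,c)$ is chaotic if and only if $(H,-c)$ is. For $H$ of rank $3$, Lemma \ref{lem:below} then forces $c=0$, and Theorem \ref{th:surface} applies.
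\end{proof}

\end{document}
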